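\documentclass[11pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\IND}{\mathbf 1}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Cay}{\operatorname{Cay}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\hG}{\widehat\Gamma}
\newcommand{\hB}{\widehat B}
\newcommand{\sL}{\mathsf L}
\newcommand{\sP}{\mathsf P}
\newcommand{\su}{\mathsf u}
\newcommand{\sv}{\mathsf v}
\title{Quantum mixing on Schreier graphs from expansion alone}
\author{Claude}
\date{Autonomous unpublished manuscript}

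\begin{document}
\maketitle

\begin{abstract}
We prove that expansion alone implies quantum ergodicity and quantum weak mixing for Schreier graphs converging to a Cayley graph in either of two classes. The first consists of generic Cayley graphs of any finitely generated acylindrically hyperbolic group without non-trivial finite normal subgroups: adding one random element to an arbitrary generating set is enough. The second contains the standard Cayley graphs of all surface groups and of many right-angled Coxeter and Artin groups. The results cover the whole spectrum, every eigenbasis and every bounded local observable. Weak mixing holds if and only if the finite graphs have no macroscopic sparse cut.

No spectral hypothesis is made on the limit: we prove that its spectrum is purely absolutely continuous, with bounded density. The proofs combine an estimate on the flux through a cut with a quantum version of Hopf's argument.
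\end{abstract}

\tableofcontents

\section{Introduction and main results}

By Shnirelman's theorem, ergodicity of the geodesic flow forces most eigenfunctions of the Laplacian to equidistribute. On a large finite graph, the natural substitute for ergodicity is expansion. Anantharaman and Le Masson \cite{ALM} proved quantum ergodicity for expanders converging to a regular tree. Anantharaman and Sabri \cite{AS} extended this to other trees, under a strong form of absolute continuity of the spectrum. Related theorems hold when the limit is the hyperbolic plane \cite{LMS,Hi,HLMSU}, a Bruhat--Tits building \cite{Pe} or a $\Z^d$-periodic graph \cite{MS}. In each case the limit comes with explicit recursions or an explicit harmonic analysis.

Bordenave, Letrouit and Sabri \cite{BLS} recently allowed general Cayley graphs as limits. Their theorem for arbitrary local observables \cite[Theorem 1.7]{BLS} has four hypotheses: strong convergence of the finite actions, the rapid decay property, two-sided bounds on the spectral density, and a fourth moment bound on the resolvent. Strong convergence is much more than expansion, since it requires an asymptotically optimal spectral gap for every element of the group algebra. The spectral hypotheses are hard to verify, and \cite{BLS} leaves open whether surface groups have any absolutely continuous spectrum. Later work gives logarithmic regularity of spectral measures for certain generating sets of indicable groups \cite{Bo}, absence of eigenvalues for regular hyperbolic tilings \cite{Na}, and absolutely continuous spectrum for random potentials on a hyperbolic lattice \cite{BO}. Moreover, expansion and absolute continuity together do not imply quantum ergodicity in general \cite{McK}.

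In this paper we replace all four hypotheses by expansion, for generic Cayley graphs of acylindrically hyperbolic groups and for the standard Cayley graphs of surface groups.

\subsection{Setup}

\paragraph{Cayley and Schreier graphs.}
Let $\Gamma$ be a group with unit $e$, left regular representation $\lambda$, and finite symmetric generating set $S\not\ni e$. Let $p=\sum_{s\in S}p_s s$ with $p_s=p_{s^{-1}}\in\R\setminus\{0\}$. The edges of $\Cay(\Gamma,S)$ join $x$ to $xs$, and we set
$$
(P\psi)(x)=\sum_{s\in S}p_s\psi(xs),\qquad R^z=(P-z)^{-1}.
$$
The operator $P$ on $\ell^2(\Gamma)$ commutes with $\lambda(\Gamma)$, and it is conjugate to $\lambda(p)$ by $x\mapsto x^{-1}$. Its spectral measure at $\delta_e$ is denoted by $\mu$.

Along a sequence of integers $N$, let $\rho_N$ be an action of $\Gamma$ on $[N]=\{1,\dots,N\}$, viewed as a representation by permutation matrices. It \emph{converges in distribution} if $\Tr\rho_N(x)=o(N)$ for all $x\neq e$. This is the Benjamini--Schramm convergence of the Schreier graphs to $\Cay(\Gamma,S)$. We call $(\rho_N)$ \emph{asymptotically ergodic} if, for sets $A_N\subset[N]$,
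$$
|s.A_N\,\triangle\, A_N|=o(N)\ \text{ for all }s\in S\quad\Longrightarrow\quad \min(|A_N|,N-|A_N|)=o(N).
$$
This does not depend on $S$, and it holds for every sequence of expanders.

\paragraph{Quantum ergodicity and quantum weak mixing.}
Let $(\varphi_\alpha)$ be an orthonormal eigenbasis of $P_N=\rho_N(p)$, with eigenvalues $(\lambda_\alpha)$. A \emph{local observable} is a sequence $K_N\in M_N(\C)$ with entries bounded by $1$, such that $K_N(i,j)=0$ unless $i\in T.j$, for a fixed finite $T\subset\Gamma$. Its average is
$$
\langle K_N\rangle=\sum_{t\in T}k_{N,t}\,\rho_N(t),\qquad k_{N,t}=\frac1N\sum_{i}K_N(t.i,i).
$$
\emph{Quantum ergodicity} is the statement
\begin{equation}\label{QE}
\lim_{N\to\infty}\frac1N\sum_\alpha\big|\langle\varphi_\alpha,(K_N-\langle K_N\rangle)\varphi_\alpha\rangle\big|^2=0 .
\end{equation}
It is implied by \emph{quantum weak mixing} \cite{Ze,BLS}, which we state uniformly in the energy shift:
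\begin{equation}\label{QM}
\lim_{\eta\to0}\limsup_{N\to\infty}\ \sup_{\tau\in\R}\ \frac1N\sum_{|\lambda_\beta-\lambda_\alpha-\tau|\le\eta}\big|\langle\varphi_\beta,(K_N-\langle K_N\rangle)\varphi_\alpha\rangle\big|^2=0 .
\end{equation}
These sums run over the whole spectrum, so they give the usual statements on every interval of positive $\mu$-measure. The next definition collects our conclusions.

\begin{definition}
We say that $p$ is \emph{delocalizing} if the following three statements hold.
\begin{enumerate}[{\rm(D1)}]
\item $\sup_{\Im z>0}|R^z(e,e)|<\infty$. In particular, $P$ has purely absolutely continuous spectrum and $\mu$ has a bounded density.
\item Let $(\rho_N)$ converge in distribution. Then \eqref{QM} holds for all local observables and all eigenbases if and only if $(\rho_N)$ is asymptotically ergodic. In that case \eqref{QE} holds too.
\item Let $(\rho_N)$ converge in distribution. Then for all $t\in\Gamma$ and all eigenbases,
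$$
\lim_{\eta\to0}\limsup_{N\to\infty}\frac1N\sum_\alpha\Big|\langle\varphi_\alpha,\rho_N(t)\varphi_\alpha\rangle-\frac{\Im R^{\lambda_\alpha+i\eta}(e,t)}{\Im R^{\lambda_\alpha+i\eta}(e,e)}\Big|^2=0 .
$$
\end{enumerate}
\end{definition}

By (D3), the centering term in \eqref{QE} can be replaced by one that depends on $\varphi_\alpha$ only through its eigenvalue. Identifying this term is another question of \cite[Section 1.7]{BLS}.

\subsection{Quantum mixing for generic generating sets}

A group is \emph{acylindrically hyperbolic} if it has a non-elementary acylindrical action on a Gromov hyperbolic space \cite{Os}.

\begin{theorem}\label{t:generic}
Let $\Gamma$ be a finitely generated acylindrically hyperbolic group with no non-trivial finite normal subgroup, and let $S'\not\ni e$ be any finite symmetric generating set. Fix $k\ge1$ and $M\geq 1$. Let $g_1,\dots,g_k$ be the positions at time $n$ of independent simple random walks on $\Cay(\Gamma,S')$, and put $S=S'\cup\{g_1^{\pm1},\dots,g_k^{\pm1}\}$.

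With probability tending to $1$ as $n\to\infty$, every real symmetric $p$ with support $S$ and $M^{-1}\le|p_s|\le M$ is delocalizing. This applies in particular to the adjacency operator, $p=\IND_S$.
\end{theorem}

The theorem covers all non-cyclic torsion-free hyperbolic groups, mapping class groups of closed surfaces of genus at least $3$, and $\mathrm{Out}(F_r)$ for $r\geq3$. It also covers groups without rapid decay, such as $\mathrm{SL}_3(\Z)*\Z$. Randomness enters only in the choice of $S$. Once $S$ is fixed, the conclusion holds for every converging sequence of expanders, however small their uniform spectral gap. Theorem~\ref{t:bridge} is the deterministic statement behind it.

\subsection{Quantum mixing for standard generating sets}

\begin{theorem}\label{t:standard}
The element $p=\IND_S$ is delocalizing when $S$ consists of the standard generators, and their inverses, of one of the following groups:
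\begin{enumerate}[{\rm(i)}]
\item the surface group $\langle a_1,b_1,\dots,a_{\mathfrak g},b_{\mathfrak g}\mid[a_1,b_1]\cdots[a_{\mathfrak g},b_{\mathfrak g}]\rangle$, for any $\mathfrak g\ge2$;
\item the right-angled Coxeter or Artin group of a finite vertex-transitive graph whose balls of radius $2$ contain at most a quarter of the vertices.
\end{enumerate}
\end{theorem}

Both cases follow from a geometric criterion, Theorem~\ref{t:walls}.

\subsection{Applications of the main theorems}

With generating sets as above, \eqref{QE} and \eqref{QM} hold in the following situations.
\begin{itemize}
\item \emph{Random covers of a closed surface.} A uniformly random action of a surface group on $[N]$ converges in distribution \cite{MP} and has a spectral gap \cite{MPvH}, in probability. Passing to almost surely convergent subsequences, we obtain \eqref{QE} and \eqref{QM} in probability. The observables may depend on the action.
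\item \emph{Congruence quotients.} If $\Gamma$ is a Zariski dense subgroup of $\mathrm{SL}_r(\Z)$, the Cayley graphs of its reductions modulo primes converge in distribution and are expanders \cite{SV}. The conclusion holds for every eigenbasis, despite the large multiplicities.
\item \emph{Property (T).} If $\Gamma$ has property (T), for instance a torsion-free uniform lattice in $\mathrm{Sp}(2,1)$, every sequence of transitive actions converging in distribution is covered.
\end{itemize}

\subsection{Further discussion and open questions}

\emph{Related ideas.} Asymptotic observables and smoothness estimates are standard in scattering theory \cite{DG,Ka}, and bounding a resolvent by a differential inequality goes back to Mourre \cite{Mo}. Commutators of small rank yield regularity of spectral measures in free probability \cite{Vo,CS}; for bounded densities of free convolutions, see \cite{Be}. Our irreducibility argument is close in spirit to the duplicity theorem of Hebisch, Kuhn and Steger \cite{HKS} for free groups. Behind (D3) is the fact that $\lambda(p)$ generates a maximal abelian subalgebra of $\lambda(\Gamma)''$, which is due to Pytlik \cite{Py} for the regular tree.

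\smallskip
\emph{What is not proved.} We obtain no rate of convergence. We also do not prove the small scale version of \eqref{QM} studied in \cite{BLS}, which is uniform over pairs of shrinking energy windows.

\smallskip
\emph{Arbitrary generating sets.} Theorem~\ref{t:generic} cannot hold for all generating sets, see Section~\ref{s:nec}. Our counterexample uses torsion. We do not know whether $\IND_S$ is delocalizing for every generating set of a non-cyclic torsion-free hyperbolic group.

\subsection{Organization of the paper}

Section~\ref{s:hopf} reduces (D1)--(D3) to a resolvent bound and an irreducibility property of the infinite graph. Section~\ref{s:flux} contains general lemmas for proving these. They are applied to graphs with walls in Section~\ref{s:walls}, and to graphs with an approximate bridge in Section~\ref{s:bridge}. Section~\ref{s:app} deduces the main theorems, and Section~\ref{s:nec} discusses the assumptions.

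\section{Quantum mixing and asymptotic observables}\label{s:hopf}

\subsection{Proof ideas}

If \eqref{QM} fails, time averaging produces an approximately local operator $K$ on the infinite graph which is conserved, up to a phase, by $e^{itP}$. Let $f$ be a function on $\Gamma$ that varies slowly at infinity. Once a wave has escaped, $K$ and $f$ commute on it. So $K$ commutes with the limits $f^\pm$ of $e^{itP}fe^{-itP}$ as $t\to\pm\infty$, which record where the wave goes and where it came from. As in Hopf's proof of ergodicity, we show that these two constraints leave only functions of the energy.

The link between past and future is the identity
\begin{equation}\label{comm}
[h,R^z]=R^z[P,h]R^z ,
\end{equation}
where $h$ is the indicator function, possibly smoothed, of one side of a cut. In our graphs, the transmission between two suitable regions on opposite sides is dominated by a single edge. It is therefore close to a non-zero operator of rank one. At complex energy, this gives a differential inequality that bounds the resolvent. At real energy, it gives a rank one projection in the algebra generated by the $f^\pm$, and from there irreducibility.

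\subsection{Asymptotic observables}\label{s:asymp}

Let $d$ be a left-invariant pseudo-metric on $\Gamma$, write $|x|=d(e,x)$, and assume $|s|\le1$ for $s\in S$. Balls may be infinite. In this section we assume that
\begin{equation}\label{LAP}
\sum_{|x|\le r}|R^z(e,x)|^2\le C_0\,r\qquad\text{for all } r\ge1 \text{ and } \Im z>0 .
\end{equation}
This contains (D1). We write $\mu'$ for the density of $\mu$. Since $R^z=i\int_0^\infty e^{itz}e^{-itP}dt$ and $P$ is real, \eqref{LAP} and Plancherel's theorem give
\begin{equation}\label{escape}
\int_\R\big\|e^{-|\cdot|}e^{-itP}\delta_x\big\|^2dt<\infty\qquad(x\in\Gamma).
\end{equation}

Call $f:\Gamma\to[0,1]$ \emph{tame} if for every $u\in\Gamma$ there is $C_u$ such that $|f(x)-f(xu)|\le C_ue^{-|x|}$ for all $x$. Let $\hG$ be a countable group of permutations of $\Gamma$ that contains the left translations and preserves $P$ and $d$. Let $\cF$ be a countable $\hG$-invariant set of tame functions.

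Fix a separable $\hG$-invariant unital $C^*$-subalgebra of $\ell^\infty(\Gamma)$ that contains $\cF$ and the countably many indicator functions used below. By a diagonal argument, there is a sequence $\eta_n\to0$ such that the weak operator limits
$$
f^\pm=\lim_{n\to\infty}2\eta_n\int_0^\infty e^{-2\eta_nt}\,e^{\pm itP}fe^{\mp itP}\,dt
$$
exist for all $f$ in this algebra. The maps $f\mapsto f^\pm$ are linear, positive, unital and $\hG$-equivariant, and $f^\pm$ commutes with $P$. We never assume that these maps are multiplicative.

Diagonalize $P$ by writing $\ell^2(\Gamma)=\int^\oplus\cH_E\,d\mu(E)$. Statements about $\cH_E$ are meant for $E$ in a fixed set of full $\mu$-measure on which $\mu'>0$. The vectors $\delta_x$ decompose into unit vectors $\xi_x\in\cH_E$, which span $\cH_E$ and satisfy
\begin{equation}\label{xi}
\sum_{s\in S}p_s\xi_{xs}=E\xi_x,\qquad\langle\xi_x,\xi_y\rangle=\lim_{\eta\to0}\frac{\Im R^{E+i\eta}(x,y)}{\Im R^{E+i\eta}(e,e)} .
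\end{equation}
The group $\hG$ acts unitarily on $\cH_E$ by $\pi_E(\gamma)\xi_x=\xi_{\gamma x}$. We keep the notation $f^\pm$ for the fibres of these operators. For $w\in\cH_E$ and $A\subset\Gamma$, put $\|w\|_A^2=\langle w,\IND_A^+w\rangle$. This is finitely additive in $A$, and $\|\pi_E(\gamma)w\|_{\gamma A}=\|w\|_A$.

Let $\cA_E$ be the von Neumann algebra on $\cH_E$ generated by $\{f^+,f^-:f\in\cF\}$. It is normalized by $\pi_E(\hG)$. An \emph{intertwiner} is a bounded operator $K:\cH_{E'}\to\cH_E$ such that $Kf^+=f^+K$ and $Kf^-=f^-K$ for all $f\in\cF$.

\begin{proposition}\label{p:criterion}
Assume \eqref{LAP}. Assume also that, for all $E,E'$ in a set of full $\mu$-measure,
\begin{enumerate}[{\rm(H1)}]
\item $\cA_E$ is the algebra of all bounded operators on $\cH_E$;
\item every intertwiner satisfies $K\pi_{E'}(x)=\pi_E(x)K$ for all $x\in\Gamma$.
\end{enumerate}
Then $p$ is delocalizing.
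\end{proposition}

\subsection{Conserved observables}

Let $\kappa$ be a unitary representation of $\Gamma$ on a Hilbert space $\cK$. On $\ell^2(\Gamma)\otimes\cK=\ell^2(\Gamma;\cK)$, the representation $\sL=\lambda\otimes\kappa$ commutes with $\sP=P\otimes1$.

\begin{lemma}\label{l:conserved}
Under the hypotheses of Proposition~\ref{p:criterion}, suppose that $\sL(p)\zeta=(\sP+\tau)\zeta$ for some $\tau\in\R$. Then every value $\zeta(x)$ is $\kappa$-invariant. If $\kappa$ is the trivial representation on $\C$ and $\tau=0$, then $\zeta=F(P)\delta_e$ for some $F\in L^2(\mu)$.
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to a bounded operator.} By Fell's absorption principle, $\sL$ extends to a normal representation of $\lambda(\Gamma)''$. Let $\mathrm{tr}$ be the canonical trace of this algebra. Then $\langle\zeta,\sL(a)\zeta\rangle=\mathrm{tr}(Da)$ for a positive integrable operator $D$. The equation for $\zeta$ gives $\mathrm{tr}(D\lambda(p)a)=\mathrm{tr}(Da\lambda(p))$, so $D$ commutes with $\lambda(p)$. Hence the vectors $\zeta_n=\sL(\IND_{[0,n]}(D))\zeta$ solve the same equation. They converge to $\zeta$ and satisfy $\|\sL(a)\zeta_n\|^2\le n\|a\delta_e\|^2$. We may thus assume that $Z(a\delta_e)=\sL(a)\zeta$ defines a bounded operator $Z:\ell^2(\Gamma)\to\ell^2(\Gamma;\cK)$. It satisfies
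$$
ZP=(\sP+\tau)Z,\qquad Z\lambda(x)=\sL(x)Z .
$$

\emph{Step 2: $Z$ commutes with $f^\pm$.} Let $f\in\cF$. Write $\zeta=\zeta^0+\zeta^1$ with $\zeta^0$ finitely supported, and accordingly $Z=Z_0+Z_1$. Since $Z_0\delta_x=\sum_u\delta_{xu}\otimes\kappa(x)\zeta^0(u)$ and $f$ is tame, we have $\|(fZ_0-Z_0f)\psi\|\le C\|e^{-|\cdot|}\psi\|$. Next, $e^{-itP}\delta_x=\lambda(x)e^{-it\lambda(p)}\delta_e$, so $\|Z_1e^{-itP}\delta_x\|=\|\zeta^1\|$. For a unit vector $k\in\cK$ we also have
$$
\|Z_1^*(e^{-itP}\delta_y\otimes k)\|^2=\sum_x\big|\langle\sL(x)e^{it\sP}\zeta^1,\delta_y\otimes k\rangle\big|^2\le\|\zeta^1\|^2 .
$$
With $f(t)=e^{itP}fe^{-itP}$, it follows that
\begin{align*}
\big|\langle\delta_y\otimes k,(f(t)Z-Zf(t))\delta_x\rangle\big|
&=\big|\langle e^{-itP}\delta_y\otimes k,(fZ-Zf)e^{-itP}\delta_x\rangle\big|\\
&\le2\|\zeta^1\|+C\|e^{-|\cdot|}e^{-itP}\delta_x\| .
\end{align*}
Average in $t$, use \eqref{escape}, and let $\|\zeta^1\|\to0$. This gives $f^\pm Z=Zf^\pm$.

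\emph{Step 3: conclusion.} The operator $Z_k=(1\otimes k^*)Z$ on $\ell^2(\Gamma)$ commutes with all $f^\pm$, and $Z_kP=(P+\tau)Z_k$. As $\mu$ is absolutely continuous, $Z_k$ decomposes into intertwiners $\cH_E\to\cH_{E-\tau}$. By (H2), it commutes with $\lambda(\Gamma)$. On the other hand, $\lambda(x)Z_k\lambda(x)^{-1}=Z_{\kappa(x)k}$. Applying both sides to $\delta_e$ gives $\langle\kappa(x)k,\zeta(y)\rangle=\langle k,\zeta(y)\rangle$ for all $x,y,k$, which is the first claim. If $\tau=0$, then $Z_k$ is a function of $P$ by (H1), which gives the second.
\end{proof}

\subsection{Proof of Proposition~\ref{p:criterion}}

The necessity of asymptotic ergodicity in (D2) is elementary and is proved in Section~\ref{s:nec}.

\emph{Step 1: passing to the limit.} Let $Y_N=\sum_{t\in T}a_{N,t}\rho_N(t)$, where the $a_{N,t}$ are uniformly bounded functions on $[N]$ acting by multiplication. Set
$$
\sigma_N=\frac1N\sum_{\alpha,\beta}|\langle\varphi_\beta,Y_N\varphi_\alpha\rangle|^2\,\delta_{\lambda_\beta-\lambda_\alpha}.
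$$
Any subsequence has a further subsequence along which $N^{-1}\langle a_{N,t},\rho_N(x)a_{N,t'}\rangle$ converges for all $x,t,t'$. By the GNS construction, the limits equal $\langle\zeta(t),\kappa(x)\zeta(t')\rangle$ for some unitary representation $(\kappa,\cK)$ and some $\zeta\in\ell^2(\Gamma;\cK)$ supported on $T$. Convergence in distribution gives
$$
\frac1N\Tr\big(Y_N^*\rho_N(x)Y_N\rho_N(y)\big)\longrightarrow\sum_{t=xt'y}\langle\zeta(t),\kappa(x)\zeta(t')\rangle .
$$
Hence $N^{-1}\Tr(Y_N^*P_N^iY_NP_N^j)\to\langle\zeta,\sL(p)^i\sP^j\zeta\rangle$. So $\sigma_N$ converges weakly to the spectral measure $\sigma$ of $\sL(p)-\sP$ at $\zeta$.

\emph{Step 2: proof of \eqref{QM}.} Let $(\rho_N)$ be asymptotically ergodic, and take $a_{N,t}(i)=K_N(i,t^{-1}.i)-k_{N,t}$, which has mean zero. The matrices $Y_N$ and $K_N-\langle K_N\rangle$ differ in $o(N)$ bounded entries. If \eqref{QM} failed, some limit $\sigma$ would therefore have an atom. By Lemma~\ref{l:conserved}, this is impossible if each $\zeta(t)$ is orthogonal to the $\kappa$-invariant vectors, which we now check.

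Let $q$ be the step distribution of the lazy simple random walk. The invariant component of $\zeta(t)$ is $k=\lim_n\kappa(q^n)\zeta(t)$. If $n_N\to\infty$ slowly enough, the functions $b_N=\rho_N(q^{n_N})a_{N,t}$ satisfy
$$
N^{-1}\|b_N\|^2\to\|k\|^2,\qquad \|b_N-\rho_N(s)b_N\|_1=o(N)\quad(s\in S).
$$
They are uniformly bounded and have mean zero. By the coarea formula, along a subsequence the sets $A_N=\{\Re b_N>u\}$ satisfy $|s.A_N\triangle A_N|=o(N)$ for almost every $u$. Their densities can accumulate only at $0$ and $1$. So every limit of the empirical law of $\Re b_N$ is a Dirac mass, necessarily at $0$. The same holds for $\Im b_N$, and thus $k=0$.

\emph{Step 3: proof of {\rm(D3)}.} Take $Y_N=\rho_N(t)-F(P_N)$ with $F$ a polynomial. Then $\kappa$ is trivial and $\zeta=\delta_t-F(P)\delta_e$. By Lemma~\ref{l:conserved}, the kernel of $\lambda(p)-P$ is $\int^\oplus\C\xi_e\,d\mu$. Therefore
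$$
\limsup_{N\to\infty}\frac1N\sum_\alpha\big|\langle\varphi_\alpha,\rho_N(t)\varphi_\alpha\rangle-F(\lambda_\alpha)\big|^2\le\sigma(\{0\})=\int|\langle\xi_e,\xi_t\rangle-F(E)|^2d\mu(E).
$$
This extends to continuous $F$. Take for $F$ the ratio in \eqref{xi}, which is bounded by $1$, and let $\eta\to0$. \qed

\section{The flux through a cut}\label{s:flux}

We write $vu^*$ for the operator $w\mapsto\langle u,w\rangle v$, and $\|\cdot\|_1$ for the trace norm of an operator. For a function $h$ on $\Gamma$, the kernel of $[P,h]$ is $P(x,y)(h(y)-h(x))$. We set $\Lambda=1+\sum_s|p_s|$.

\subsection{A differential inequality for the resolvent}

Let $B_0,B_1\subset\Gamma$, and let $h:\Gamma\to[0,1]$ be equal to $j$ on $B_j$. For $\Im z>0$ and $\theta\ge0$, define a number and a probability measure on $\Gamma$ by
$$
m(\theta)=\sum_xe^{-2\theta|x|}|R^z(e,x)|^2,\qquad\nu_\theta(x)=\frac{e^{-2\theta|x|}|R^z(e,x)|^2}{m(\theta)} .
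$$
Put $u_x=\IND_{B_0}e^{-\theta|\cdot|}R^{\bar z}\delta_x$ and $v_x=\IND_{B_1}e^{-\theta|\cdot|}R^z\delta_x$. By \eqref{comm},
\begin{equation}\label{Jtheta}
J_\theta:=\IND_{B_1}e^{-\theta|\cdot|}R^ze^{-\theta|\cdot|}\IND_{B_0}=\sum_{x,y}[P,h](x,y)\,v_xu_y^* .
\end{equation}
By translation invariance, up to factors lying between $e^{-2\theta|x|}$ and $e^{2\theta|x|}$,
\begin{equation}\label{norms}
\|u_x\|^2\simeq m(\theta)\,\nu_\theta(x^{-1}B_0),\qquad\|v_x\|^2\simeq m(\theta)\,\nu_\theta(x^{-1}B_1).
\end{equation}

\begin{lemma}\label{l:LAP}
Suppose that $\#\{x\in B_1:xu\in B_0\}\le C|u|$ for all $u\in\Gamma$. Suppose also that $\|J_\theta\|\ge c\,m(\theta)$ whenever $|z|\le\Lambda$ and $0<\theta\le\theta_0$, with $c>0$. Then \eqref{LAP} holds, with $C_0$ depending only on $C,c,\theta_0$.
\end{lemma}

\begin{proof}
If $|z|>\Lambda$ then $\|R^z\|\le1$, so assume $|z|\le\Lambda$. Bounding $\|J_\theta\|$ by the Hilbert--Schmidt norm and using $|x|+|xu|\ge|u|$, we get
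$$
c^2m(\theta)^2\le\sum_u|R^z(e,u)|^2\sum_{x\in B_1,\ xu\in B_0}e^{-2\theta(|x|+|xu|)}\le-\frac C2\,m'(\theta).
$$
Thus $(1/m)'\ge2c^2/C$, and $m(\theta)\le C/(2c^2\theta)$. Take $\theta=\theta_0/r$.
\end{proof}

\subsection{The flux at fixed energy}

We now assume \eqref{LAP} and use the notation of Section~\ref{s:asymp}.

\begin{lemma}\label{l:flux}
Let $h,f_0,f_1\in\cF$ and $F_j=(f_j^+)^{1/2}$. Suppose that $\sum_{x,y}|[P,h](x,y)|\,\|F_j\xi_x\|^2$ is bounded uniformly in $E$, for $j=0,1$. Then the series
\begin{equation}\label{JE}
J(E)=\sum_{x,y}[P,h](x,y)\,(F_1\xi_x)(F_0\xi_y)^*
\end{equation}
converges in trace norm, and $2\pi i\,\mu'(E)J(E)=F_1(h^+-h^-)F_0$ on $\cH_E$. In particular $J(E)\in\cA_E$.
\end{lemma}

\begin{proof}
Convergence follows from the Cauchy--Schwarz inequality. For $\psi_0,\psi_1\in\ell^2(\Gamma)$, the function
$$
a^j_x(t)=\langle\delta_x,e^{-itP}F_j\psi_j\rangle=\int e^{-itE}\langle F_j\xi_x,\psi_j(E)\rangle\,\mu'(E)\,dE
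$$
is a Fourier transform. As $\mu'$ is bounded, Plancherel's theorem and the hypothesis show that $\sum_{x,y}|[P,h](x,y)|\,\|a^j_x\|_{L^2}^2<\infty$. The derivative of $t\mapsto\langle F_1\psi_1,e^{itP}he^{-itP}F_0\psi_0\rangle$ equals $i\sum_{x,y}[P,h](x,y)\overline{a^1_x(t)}a^0_y(t)$, so it is integrable. Integrating it over $\R$ and using Plancherel's theorem again,
$$
\langle F_1\psi_1,(h^+-h^-)F_0\psi_0\rangle=2\pi i\int\langle\psi_1(E),J(E)\psi_0(E)\rangle\,\mu'(E)\,d\mu(E).\qedhere
$$
\end{proof}

The angle $\angle(u,v)=\arccos\big(|\langle u,v\rangle|/\|u\|\|v\|\big)$ is a metric on complex lines.

\begin{lemma}\label{l:rank}
Let $J=vu^*+D\in\cA_E$, with $u,v\neq0$ and $\|D\|_1\le\delta\|u\|\|v\|$ for some $\delta\le1/3$. Then the top singular value of $J$ is simple, and its unit singular vectors $\su$ and $\sv=J\su/\|J\|$ satisfy
$$
\angle(u,\su)+\angle(v,\sv)\le\arcsin\delta .
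$$
The projection $\Pi$ onto $\overline{\cA_E\su}$ is a minimal central projection of $\cA_E$. Its range contains $\sv$, and $\cA_E$ contains all bounded operators on this range.
\end{lemma}

\begin{proof}
Assume $\|u\|=\|v\|=1$, and call the two angles $\phi,\phi'$. The first singular value is at least $1-\delta$ and the second is at most $\delta$. With $Q=\su\su^*$ and $Q'=\sv\sv^*$, we have $Q'J(1-Q)=(1-Q')JQ=0$. Hence
$$
\sin(\phi+\phi')=\|Q'D(1-Q)\|_1+\|(1-Q')DQ\|_1\le\|D\|_1\le\delta .
$$
Also $\cos\phi\cos\phi'\ge\|J\|-\delta\ge1/3$, which excludes $\phi+\phi'\ge\pi-\arcsin\delta$. Finally, $Q$ is a spectral projection of $J^*J$. So $\cA_E$ contains $(a\su)(b\su)^*=aQb^*$ for all $a,b\in\cA_E$, and the remaining claims follow.
\end{proof}

Recall that two minimal central projections are equal or orthogonal.

\begin{lemma}\label{l:char}
Assume {\rm(H1)} at $E$ and $E'$. Every non-zero intertwiner is a multiple of a unitary intertwiner $K$. There is a homomorphism $\chi:\hG\to\{\pm1\}$ such that $K\pi_{E'}(\gamma)=\chi(\gamma)\pi_E(\gamma)K$. In the setting of Lemma~\ref{l:flux}, $KJ(E')K^*$ is a positive multiple of $J(E)$.
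\end{lemma}

\begin{proof}
By Schur's lemma, the intertwiners form a line spanned by a unitary $K$. Since $\cF$ is invariant, $\pi_E(\gamma)^{-1}K\pi_{E'}(\gamma)$ is an intertwiner. So it equals $\chi(\gamma)K$ for a character $\chi$. Complex conjugation on $\ell^2(\Gamma)$ commutes with $P$. It induces antiunitary involutions $\mathsf C_E$ which commute with $\pi_E$ and exchange $f^+$ and $f^-$. Thus $\mathsf C_EK\mathsf C_{E'}$ is an intertwiner with character $\bar\chi$, and $\chi=\bar\chi$. The last claim follows from Lemma~\ref{l:flux}, the multiple being $\mu'(E)/\mu'(E')$.
\end{proof}

\section{Cayley graphs with walls}\label{s:walls}

In this section $p=\IND_S$. A directed edge $a$ goes from $a_-$ to $a_+$, and $\bar a$ is its reverse.

\begin{definition}
A \emph{wall structure} on $\Cay(\Gamma,S)$ consists of a countable group $\hG\supset\Gamma$ of graph automorphisms, transitive on directed edges, and of $\hG$-equivariant families of sets $H_a,B_a\subset\Gamma$ with the following properties.
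\begin{enumerate}[{\rm(W1)}]
\item $a_+\in H_a$ and $H_{\bar a}=\Gamma\setminus H_a$. The edges $b$ entering $H_a$ are pairwise disjoint and satisfy $H_b=H_a$. These edges and their reverses form the \emph{wall} $W_a$. Their endpoints form the \emph{carrier} $N_a$.
\item $B_a$ is disjoint from $H_a$, and up to a finite set it is a finite Boolean combination of sets $H_b$. The sets $B_b$, $b\in W_a$, are pairwise disjoint.
\item Every vertex belongs to $B_a$ for at least three quarters of the edges $a$ with $a_-=e$.
\item Let $d(x,y)$ be the least number of steps from $x$ to $y$, where a step joins two vertices of a common carrier. Then $\#\{a:x\in B_a,\ y\in B_{\bar a}\}\le C\,d(x,y)$ for some constant $C$.
\end{enumerate}
\end{definition}

One should think of $B_a$ as a set of vertices that approach the wall $W_a$ at the edge $a$.

\begin{theorem}\label{t:walls}
If $\Cay(\Gamma,S)$ has a wall structure, then $\IND_S$ is delocalizing.
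\end{theorem}

\begin{lemma}\label{l:transport}
Let $(\nu_x)_{x\in\Gamma}$ be a $\hG$-equivariant family of finitely additive probability measures, defined on an algebra containing the sets $B_a$. For every $a$,
$$
\nu_{a_-}(B_a)\ge\frac34,\qquad\sum_{x\in N_a\setminus\{a_-\}}\nu_x(B_a)\le\frac14 .
$$
\end{lemma}

\begin{proof}
Neither quantity depends on $a$, so we may average over the edges with $a_-=e$. The first bound is then (W3). For the second, $b\mapsto b_-$ is a bijection from $W_a$ to $N_a$. Translating $b_-$ to $e$ and using (W2),
$$
\sum_{a_-=e}\ \sum_{b\in W_a\setminus\{a\}}\nu_{b_-}(B_a)=\sum_{b_-=e}\ \sum_{a\in W_b\setminus\{b\}}\nu_e(B_a)\le\sum_{b_-=e}\big(1-\nu_e(B_b)\big)\le\frac{|S|}4 .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:walls}]
We use the metric $d$ of (W4), for which carriers have diameter $1$. Let $\cF$ consist of the functions $\IND_{H_a}$ and $\IND_{B_a}$. They are tame: if $H_a$ separates $x$ from $xu$, then $d(x,N_a)$ is at most the word length of $u$.

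Let $h=\IND_{H_a}$. By (W1), $[P,h]$ is a signed permutation matrix on $N_a$. So for any vectors $u_x,v_x$,
\begin{equation}\label{wallsum}
\Big\|v_{a_+}u_{a_-}^*+\sum_{x,y}[P,h](x,y)\,v_xu_y^*\Big\|_1\le\Big(\sum_{x\in N_a\setminus\{a_+\}}\|v_x\|^2\Big)^{1/2}\Big(\sum_{y\in N_a\setminus\{a_-\}}\|u_y\|^2\Big)^{1/2}.
\end{equation}

\emph{Step 1: the resolvent bound.} Take $a_-=e$, $B_0=B_a$ and $B_1=B_{\bar a}$. Lemma~\ref{l:transport} applies to the translates of $\nu_\theta$. With \eqref{norms} and \eqref{wallsum}, it gives $\|J_\theta\|\ge(\frac34e^{-\theta}-\frac14e^{2\theta})m(\theta)$. The counting hypothesis of Lemma~\ref{l:LAP} follows from (W4), applied to the edges $x^{-1}a$. Hence \eqref{LAP} holds.

\emph{Step 2: proof of {\rm(H1)}.} Let $J_a(E)$ be given by \eqref{JE} with $f_0=\IND_{B_a}$ and $f_1=\IND_{B_{\bar a}}$. Apply Lemma~\ref{l:transport} to $\nu_x(A)=\|\xi_x\|_A^2$. It gives the hypothesis of Lemma~\ref{l:flux}. With $u=F_0\xi_{a_-}$ and $v=F_1\xi_{a_+}$, it also gives
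\begin{equation}\label{wallJ}
\|u\|^2=\|v\|^2\ge\frac34,\qquad\|J_a(E)+vu^*\|_1\le\frac14 .
\end{equation}
So Lemma~\ref{l:rank} applies with $\delta=1/3$. Let $\su_a,\sv_a,\Pi_a$ be the objects it provides. Since $J_{\bar a}=J_a^*$, we have $\C\sv_a=\C\su_{\bar a}$ and $\Pi_a=\Pi_{\bar a}$.

An element of $\hG$ reversing $a$ shows that the two angles in Lemma~\ref{l:rank} are equal. Each is therefore less than $\pi/12$. As $F_0\ge F_0^2$, we also have $\cos\angle(\xi_{a_-},u)\ge\|u\|\ge\cos(\pi/6)$. Hence
\begin{equation}\label{45}
\angle(\xi_{a_-},\su_a)<\pi/4 .
\end{equation}
If $a_-=b_-$, it follows that $\su_a$ and $\su_b$ are not orthogonal, so $\Pi_a=\Pi_b$. The graph is connected, so all the $\Pi_a$ equal one projection $\Pi$, which commutes with $\pi_E(\hG)$.

The families $\Pi\xi_x$ and $(1-\Pi)\xi_x$ are then equivariant. Applying Lemma~\ref{l:transport} and \eqref{wallsum} to them,
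$$
0=\|(1-\Pi)J_a(E)\Pi\|\ge\Big(\frac34-\frac14\Big)\|(1-\Pi)\xi_e\|\,\|\Pi\xi_e\| .
$$
The $\xi_x$ span $\cH_E$ and $\Pi\neq0$, so $\Pi=1$. This proves (H1).

\emph{Step 3: proof of {\rm(H2)}.} Let $K$ and $\chi$ be as in Lemma~\ref{l:char}, and write $\xi'_x$ for the vectors of $\cH_{E'}$. Take $a_-=e$. The unitary $K$ maps the top singular lines of $J_a(E')$ to those of $J_a(E)$. So \eqref{45} gives $\langle\xi_e,K\xi'_e\rangle\ne0$. The stabilizer of $e$ in $\hG$ fixes $\xi_e$ and $\xi'_e$, so $\chi=1$ on it.

Let $\gamma\in\hG$ reverse $a$. Then $\pi_E(\gamma)u=v$, and \eqref{wallJ} gives $\Re\Tr(\pi_E(\gamma)^{-1}J_a(E))\le-1/2$. The same holds at $E'$. By Lemma~\ref{l:char}, the ratio of these two traces is a positive multiple of $\chi(\gamma)$. Hence $\chi(\gamma)=1$. The stabilizer and $\gamma$ generate $\hG$, so $\chi=1$. Proposition~\ref{p:criterion} concludes the proof.
\end{proof}

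\section{Cayley graphs with an approximate bridge}\label{s:bridge}

For a pseudo-metric $d$, let $(x|y)_w=\frac12(d(w,x)+d(w,y)-d(x,y))$ and $(x|y)=(x|y)_e$.

\begin{definition}
Let $g\in S$ with $g\ne g^{-1}$ and $S\neq\{g,g^{-1}\}$. We call $g$ an \emph{$\e$-bridge} if there is a left-invariant pseudo-metric on $\Gamma$ such that:
\begin{enumerate}[{\rm(B1)}]
\item $(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\e$ for all $w,x,y,z\in\Gamma$;
\item $|s|\le|g|=1$ for all $s\in S$;
\item the function $\beta(x)=(x|g)\in[0,1]$ changes by at most $\e$ along every edge other than $\{e,g\}$.
\end{enumerate}
\end{definition}

The model is the generator of $\Z$ in a free product $\Gamma_0*\Z$, which is a $0$-bridge. For $\e>0$, the group need not split at all.

\begin{theorem}\label{t:bridge}
For every $M$ there is $\e>0$ with the following property. If $|S|\le M$, if $M^{-1}\le|p_s|\le M$ for all $s\in S$, and if $S$ contains an $\e$-bridge, then $p$ is delocalizing.
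\end{theorem}

We rescale so that $p_g=1$. In this section, the constants $c,C>0$ and those implicit in $O(\cdot)$ depend only on $M$. We take $\e<1/100$, and small in terms of them. Set $\hG=\Gamma$ and $S_0=(S\setminus\{g,g^{-1}\})\cup\{e\}$.

\subsection{Construction of a cut}

Define
\begin{gather*}
B_0=\{\beta<\tfrac1{10}\},\quad B_1=\{\beta>\tfrac9{10}\},\quad\hB_0=\{\beta\le\tfrac14\},\quad\hB_1=\{\beta\ge\tfrac34\},\quad\hB=\hB_0\cup\hB_1,\\
U_\pm=\{x:(x|g^{\pm1})\ge\tfrac1{10}\},\qquad U=U_+\cup U_-,\qquad V=\Gamma\setminus U .
\end{gather*}
Since $\beta(gx)=1-(x|g^{-1})$, we have
\begin{equation}\label{sets}
B_0=\Gamma\setminus U_+,\qquad g^{-1}B_1=\Gamma\setminus U_-,\qquad\hB_1\subset U_+,\qquad g^{-1}\hB_0\subset U_- .
\end{equation}

\begin{lemma}\label{l:pingpong}
We have $U_+\cap U_-=\emptyset$ and $S_0\subset V$. Moreover $g^kV\subset U$ for $k\ne0$, and $sU\subset V$ for $s\in S_0^2\setminus\{e\}$.
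\end{lemma}

\begin{proof}
By (B3) and invariance, if $y=xg^{\pm1}$, then $w\mapsto(w|y)_x$ changes by at most $\e$ along every edge other than $\{x,y\}$. This gives $S_0\subset V$ and $(g|g^{-1})\le\e$. So $U_+\cap U_-=\emptyset$ by (B1). By \eqref{sets}, $g^{\pm1}(\Gamma\setminus U_\mp)\subset U_\pm$, and $g^kV\subset U$ follows by induction.

Suppose that $w\in U\cap sU$. Then $(w|y)_e\ge\frac1{10}$ and $(w|y')_s\ge\frac1{10}$ for some $y\in\{g^{\pm1}\}$ and $y'\in\{sg^{\pm1}\}$. The first remark gives $(s|y)_e\le2\e$ and $(e|y')_s\le2\e$. In particular $s\notin\{e,y\}$, so it also gives $(y'|y)_e\le3\e$. By (B1), $(s|w)_e$ and $(e|w)_s$ are at most $3\e$. Their sum is $|s|$, so $(w|y')_e\ge\frac1{10}-6\e$. Then (B1) gives $(y|y')_e\ge\frac1{10}-7\e>3\e$, a contradiction.
\end{proof}

\begin{lemma}\label{l:count}
For $u\in\Gamma$ and $r\ge0$, at most $20\min(|u|,r+1)$ elements $x$ satisfy both $|x|\le r$ and $|\beta(x)-\beta(xu)|\ge\frac1{10}$.
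\end{lemma}

\begin{proof}
The quantity
$$
[a,b;a',b']=(b'|b)_a-(a'|b)_a=(a|a')+(b|b')-(a|b')-(a'|b)
$$
is left-invariant and symmetric in the two pairs. Hence $\beta(xu)-\beta(x)=(x^{-1}g|u)-(x^{-1}|u)$. For $x$ as in the statement, write $\{x^{-1},x^{-1}g\}=\{a,b\}$ with $t:=(a|u)\le(b|u)-\frac1{10}$. Then $0\le t\le\min(|u|,r+1)-\frac1{10}$. It suffices to show that the numbers $t$ are $\frac1{20}$-separated.

Suppose that $x'\ne x$ gives $a',b',t'$ with $t\le t'\le t+\frac1{20}$. By (B1),
$$
(a|a')\ge t-\e,\quad(b|b')\ge t+\tfrac1{10}-\e,\quad(a|b')\le t+\e,\quad(a'|b)\le t'+\e .
$$
So $[a,b;a',b']\ge\frac1{20}-4\e>\e$. This contradicts (B3), because $\{a,b\}$ and $\{a',b'\}$ are distinct translates of $\{e,g\}$.
\end{proof}

Let $\omega(x)=e^{-|x|}\IND(0.35\le\beta(x)\le0.65)$. Lemma~\ref{l:count} implies the pointwise bound
\begin{equation}\label{overlap}
\sum_{x\in\Gamma}\omega(x)\,e^{|x|/2}\,\IND_{x^{-1}\hB}\le C .
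\end{equation}

\begin{lemma}\label{l:cut}
There are tame functions $h,f_0,f_1$ such that $\IND_{B_j}\le f_j\le\IND_{\hB_j}$, $h=j$ on $\hB_j$, and $[P,h]=\delta_e\delta_g^*-\delta_g\delta_e^*+D$, where for all non-negative families $(a_x),(b_y)$,
\begin{equation}\label{error}
\sum_{x,y}|D(x,y)|\,a_xb_y\le C\e\Big(\sum_x\omega(x)a_x^2\Big)^{1/2}\Big(\sum_y\omega(y)b_y^2\Big)^{1/2}.
\end{equation}
Moreover $\sum_y|D(x,y)|\le C\e\,\omega(x)$.
\end{lemma}

\begin{proof}
Let $\varrho_0(x,y)=2^{-(x|y)/\e}$ for $x\neq y$, and $\varrho_0(x,x)=0$. By (B1), $\varrho_0(x,z)\le2\max\{\varrho_0(x,y),\varrho_0(y,z)\}$. For such a function, Frink's lemma \cite{Fr} provides a metric $\varrho$ with $\varrho_0/4\le\varrho\le\varrho_0$. For $0\le t\le0.9$, put
$$
\phi_t(x)=\min\big\{1,\ 4\cdot2^{(t+\e)/\e}\varrho(x,\{\beta\le t\})\big\}.
$$
If $\beta(y)\le t$ and $\beta(x)>t+\e$, then $(x|y)\le t+\e$ by (B1). So $\phi_t=0$ on $\{\beta\le t\}$ and $\phi_t=1$ on $\{\beta>t+\e\}$. As $(x|xu)\ge|x|-|u|$, we have $|\phi_t(x)-\phi_t(xu)|\le4\cdot2^{(1+|u|-|x|)/\e}$. Thus the functions
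$$
f_0=1-\phi_{0.1},\qquad f_1=\phi_{0.8},\qquad h=5\int_{0.4}^{0.6}\phi_t\,dt
$$
are tame and take the required values.

Let $\{x,y\}$ be an edge other than $\{e,g\}$. By (B3), the set of $t$ with $\phi_t(x)\neq\phi_t(y)$ has measure at most $2\e$. Hence
$$
|h(x)-h(y)|\le\min\big\{10\e,\ 4\cdot2^{(2-|x|)/\e}\big\}\le C\e\,e^{-|x|}.
$$
The difference vanishes unless $0.35\le\beta(x)\le0.65$. So $|D(x,y)|\le C\e\min(\omega(x),\omega(y))$. Both bounds follow, since degrees are at most $M$.
\end{proof}

\subsection{The resolvent bound}

We first show that approximate eigenvectors put a definite part of their mass on $V$.

\begin{lemma}\label{l:obs}
For $\psi\in\ell^2(\Gamma)$ and $|z|\le\Lambda$,
$$
\|\psi\|\le C\|\IND_V\psi\|+C\|\IND_{\Gamma\setminus\{e\}}(\lambda(p)-z)\psi\| .
$$
\end{lemma}

\begin{proof}
Let $\Delta$ be the sum of the two norms on the right. Recall that $\lambda(p)\psi(x)=\sum_sp_s\psi(sx)$. Define $\psi_k\in\ell^2(V)$ by $\psi_k(x)=\psi(g^kx)$. By Lemma~\ref{l:pingpong}, the sets $g^kV$ are disjoint, so $\sum_k\|\psi_k\|^2\le\|\psi\|^2$. For $k\ne0$, we have $e\notin g^kV$, and $sg^kV\subset V$ for all $s\in S_0\setminus\{e\}$. Restricting $(\lambda(p)-z)\psi$ to $g^kV$ gives
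$$
\|\psi_{k+1}+\psi_{k-1}-z\psi_k\|\le C\Delta\quad(k\neq0),\qquad\|\psi_0\|\le\Delta .
$$
Let $Q_0=0$, $Q_1=1$ and $Q_{k+1}=zQ_k-Q_{k-1}$. By induction, $\|\psi_{\pm k}-Q_k\psi_{\pm1}\|\le C^k\Delta$ for $k\ge1$. The identity $Q_k^2-Q_{k-1}Q_{k+1}=1$ implies $\sum_{k=1}^{3n}|Q_k|^2\ge n$. Thus, for every $n\geq1$,
$$
\|\psi_{\pm1}\|\le n^{-1/2}\|\psi\|+C_n\Delta .
$$

Now fix $s_0\in S_0\setminus\{e\}$, and restrict $(\lambda(p)-z)\psi$ to $s_0^{-1}U\subset V\setminus\{e\}$. Since $ss_0^{-1}U\subset V$ for $s\in S_0\setminus\{s_0\}$, we obtain
$$
|p_{s_0}|\,\|\IND_U\psi\|\le\|\psi_1\|+\|\psi_{-1}\|+C\Delta\le2n^{-1/2}\|\psi\|+C'_n\Delta .
$$
Choose $n=\lceil16/p_{s_0}^2\rceil$ and use $\|\psi\|\le\|\IND_U\psi\|+\Delta$.
\end{proof}

If two finitely additive probability measures satisfy $\nu(V),\nu'(V)\ge c$, then
\begin{equation}\label{gap}
\sqrt{(1-\nu(U_-))(1-\nu'(U_+))}-\sqrt{\nu(U_+)\nu'(U_-)}\ge c ,
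\end{equation}
because $\sqrt{(a+c)(b+c)}\ge\sqrt{ab}+c$ for $a,b\ge0$.

\begin{lemma}\label{l:bridgeLAP}
The bound \eqref{LAP} holds, with $C_0$ depending only on $M$.
\end{lemma}

\begin{proof}
Let $|z|\le\Lambda$ and $\psi=e^{-\theta|\cdot|}R^z\delta_e$. We have $(\lambda(p)-z)R^z\delta_e=\delta_e$ and $\big||sx|-|x|\big|\le1$ for $s\in S$. So $\|(\lambda(p)-z)\psi-\delta_e\|\le C\theta\|\psi\|$ for $\theta\le1$. By Lemma~\ref{l:obs}, there is $\theta_0\in(0,\frac14]$, depending only on $M$, such that
\begin{equation}\label{nuV}
\nu_\theta(V)\ge c\qquad(0\le\theta\le\theta_0).
\end{equation}
In \eqref{Jtheta}, the contribution of $D$ has norm at most $C\e\,m(\theta)$, by \eqref{norms}, \eqref{error} and \eqref{overlap}. The remaining part is $v_eu_g^*-v_gu_e^*$. By \eqref{norms}, \eqref{sets} and \eqref{gap}, its norm is at least
$$
\|v_g\|\|u_e\|-\|v_e\|\|u_g\|\ge(c-C\theta)\,m(\theta).
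$$
After decreasing $\theta_0$ and $\e$, we get $\|J_\theta\|\ge\frac c2m(\theta)$. Lemma~\ref{l:count} gives the other hypothesis of Lemma~\ref{l:LAP}.
\end{proof}

\subsection{Outgoing waves}

Let $\cF$ be the set of translates of $h,f_0,f_1$. The notation of Section~\ref{s:asymp} is now available. By Lemma~\ref{l:obs}, $\IND_V+(\lambda(p)-E_0)^2\ge c$ as operators, for all rational $E_0\in[-\Lambda,\Lambda]$. Time averaging fixes $\lambda(p)$, so $\IND_V^++(\pi_E(p)-E_0)^2\ge c$ on $\cH_E$. Letting $E_0\to E$, we find
\begin{equation}\label{fibreV}
\|w\|_V^2\ge c\|w\|^2\qquad\text{whenever }\pi_E(p)w=Ew .
\end{equation}
By \eqref{xi}, this applies to $w=\xi_e$.

\begin{lemma}\label{l:out}
The following hold for $\mu$-almost every $E$.
\begin{enumerate}[{\rm(a)}]
\item For $j=0,1$, there are $\alpha,\alpha'\in\C$ with $\max(|\alpha|,|\alpha'|)\ge\frac12$ and $\|\alpha\xi_e+\alpha'\xi_g\|_{\hB_j}\le C\e$.
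\item $\big\|\sum_{s\in S_0}\phi(s)\xi_s\big\|\ge c\|\phi\|$ for all $\phi\in\ell^2(S_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R=R^z$ with $|z|\le\Lambda$. Let $\phi$ be supported on at most $M$ points of $\{|x|\le3\}$, and put $\psi=R\phi$. By \eqref{comm},
$$
h\psi-Rh\phi=\psi(g)R\delta_e-\psi(e)R\delta_g+RD\psi .
$$
Lemma~\ref{l:bridgeLAP} gives $\sum_y\omega(y)|\psi(y)|^2\le C\|\phi\|^2$, and \eqref{overlap} gives $\sum_x\omega(x)\|\IND_{\hB}R\delta_x\|^2\le C\|R\delta_e\|^2$. So by \eqref{error},
\begin{equation}\label{outgoing}
\big\|\IND_{\hB}\big(\psi(g)R\delta_e-\psi(e)R\delta_g-h\psi+Rh\phi\big)\big\|\le C\e\,\|\phi\|\,\|R\delta_e\| .
\end{equation}

(a) Take $\phi=\delta_e$ and $\phi=\delta_g$. We get $\|\IND_{\hB_j}(\alpha R\delta_e+\alpha'R\delta_g)\|\le C\e\|R\delta_e\|$ for each of the pairs
$$
(\alpha,\alpha')=\big(R(e,g)-j,\ -R(e,e)\big),\qquad(\alpha,\alpha')=\big(R(e,e),\ 1-j-R(e,g)\big).
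$$
These coefficients are bounded analytic functions of $z$, so they have boundary values almost everywhere. Two of them add up to $\pm1$. It remains to pass the inequality to the limit. For this it suffices to know that, for $f=\IND_{\hB_j}$ and $f=1$,
$$
\frac{\eta_n}\pi\big\langle R^{E+i\eta_n}\delta_x,fR^{E+i\eta_n}\delta_y\big\rangle\longrightarrow\mu'(E)\langle\xi_x,f^+\xi_y\rangle\qquad\text{weak-$*$ in }L^\infty(dE).
$$
The left side is uniformly bounded, since $\eta\|R^{E+i\eta}\delta_x\|^2=\Im R^{E+i\eta}(e,e)$. Its Fourier transform at $t'$ is
$$
2\eta_n\int_{\max(0,-t')}^\infty e^{-\eta_n(2t+t')}\big\langle\delta_x,e^{itP}fe^{-itP}e^{-it'P}\delta_y\big\rangle\,dt .
$$
This converges boundedly to $\langle\delta_x,f^+e^{-it'P}\delta_y\rangle$, which is the Fourier transform of the right side.

(b) By \eqref{sets} and \eqref{nuV} with $\theta=0$, both $\|\IND_{B_1}R\delta_g\|-\|\IND_{B_1}R\delta_e\|$ and $\|\IND_{B_0}R\delta_e\|-\|\IND_{B_0}R\delta_g\|$ are at least $c\|R\delta_e\|$. Hence, for all $\alpha,\alpha'$,
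$$
\|\IND_{\hB}(\alpha R\delta_e+\alpha'R\delta_g)\|\ge c\max(|\alpha|,|\alpha'|)\,\|R\delta_e\| .
$$
Let $\phi$ be supported on $S_0$, and let $x\in S_0^2\cup S_0g^{-1}$. By (B3), $h$ is constant on $x^{-1}S_0$. Applying \eqref{outgoing} to $\lambda(x)^{-1}\phi$ therefore gives
$$
|\psi(x)|+|\psi(xg)|\le C\,\frac{\|\psi\|}{\|R\delta_e\|}+C\e\|\phi\| .
$$
This bounds $\psi$ on $S_0$ and on all its neighbours. As $\phi=(P-z)\psi$, the same bound holds for $\|\phi\|$. For small $\e$ we deduce that $\|\phi\|^2\le C\langle\phi,(\Im R)\phi\rangle/\Im R(e,e)$. Let $\Im z\to0$ and use \eqref{xi}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:bridge}}

We check (H1) and (H2). Let $F_j=(f_j^+)^{1/2}$.

\emph{Step 1: the flux is almost of rank one.} By Lemma~\ref{l:cut} and \eqref{overlap}, Lemma~\ref{l:flux} applies, and in trace norm
\begin{equation}\label{bridgeJ}
J(E)=(F_1\xi_e)(F_0\xi_g)^*-(F_1\xi_g)(F_0\xi_e)^*+O(\e).
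\end{equation}
Let $\Pi_0,\Pi_1$ be projections commuting with $\cA_E$ and $\pi_E(\Gamma)$. Then $\Pi_1J(E)\Pi_0$ has the same expansion, with $F_j\Pi_j$ in place of $F_j$ and with error $O(\e\|\Pi_0\xi_e\|\|\Pi_1\xi_e\|)$. The vectors $\Pi_j\xi_e$ satisfy \eqref{fibreV}. So \eqref{sets} and \eqref{gap} give
\begin{equation}\label{mixed}
\|\Pi_1J(E)\Pi_0\|\ge c\,\|\Pi_0\xi_e\|\,\|\Pi_1\xi_e\| .
\end{equation}
In particular $\|J(E)\|\ge c$. By \eqref{sets} and \eqref{fibreV}, $\|F_1\xi_g\|$ and $\|F_0\xi_e\|$ are also at least $c$. Lemma~\ref{l:out}(a) then shows that $F_1\xi_e$ is within $O(\e)$ of $\C F_1\xi_g$, and that $F_0\xi_g$ is within $O(\e)$ of $\C F_0\xi_e$. So Lemma~\ref{l:rank} applies with $\delta=O(\e)$. It yields $\su,\sv$ and $\Pi$, with
\begin{equation}\label{angles}
\angle(F_0\xi_e,\su)+\angle(F_1\xi_g,\sv)=O(\e).
\end{equation}

\emph{Step 2: proof of {\rm(H1)}.} Each projection $\Pi^x=\pi_E(x)\Pi\pi_E(x)^{-1}$ is equal or orthogonal to $\Pi$. Put $F_2=\pi_E(g)^{-1}F_1\pi_E(g)\in\cA_E$. By \eqref{sets}, for every $w\in\cH_E$,
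\begin{equation}\label{cover}
\|F_0w\|^2+\|F_2w\|^2\ge\|w\|^2+\|w\|_V^2,\qquad\min(\|F_0w\|,\|F_2w\|)\ge\|w\|_V .
\end{equation}
By \eqref{angles}, the vectors $(1-\Pi)F_0\xi_e$ and $(1-\Pi^{g^{-1}})F_2\xi_e$ are $O(\e)$. Hence
$$
1+c\le\|F_0\xi_e\|^2+\|F_2\xi_e\|^2\le\|\Pi\xi_e\|^2+\|\Pi^{g^{-1}}\xi_e\|^2+O(\e^2).
$$
So the two projections are not orthogonal, and $\Pi^{g^{-1}}=\Pi=\Pi^g$. Now \eqref{cover}, with $w=(1-\Pi)\xi_e$, gives $(1-\Pi)\xi_e=O(\e)$. By translation, $(1-\Pi^x)\xi_x=O(\e)$ for all $x$. Applying $1-\Pi$ to $\sum_sp_s\xi_s=E\xi_e$, we get
$$
\sum_{s\in S_0:\ \Pi^s\neq\Pi}p_s\xi_s=O(\e).
$$
By Lemma~\ref{l:out}(b), the sum is empty. Thus $\Pi$ commutes with $\pi_E(\Gamma)$. As $(1-\Pi)J(E)\Pi=0$, \eqref{mixed} forces $\Pi=1$. This proves (H1).

\emph{Step 3: proof of {\rm(H2)}.} Let $K$ and $\chi$ be as in Lemma~\ref{l:char}, and let $\tilde\xi_x\in\cH_E$ be the image under $K$ of the vector $\xi_x$ of $\cH_{E'}$. Then $\tilde\xi_x=\chi(x)\pi_E(x)\tilde\xi_e$. The unitary $K$ matches the top singular lines of $J(E')$ and $J(E)$. So \eqref{angles}, at both energies, gives scalars $\alpha,\alpha'$ with
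$$
F_0(\tilde\xi_e-\alpha\xi_e)=O(\e),\qquad F_2(\tilde\xi_e-\alpha'\xi_e)=O(\e).
$$
The second inequality in \eqref{cover} and \eqref{fibreV} give $\alpha-\alpha'=O(\e)$. The first then gives $\tilde\xi_e=\alpha\xi_e+O(\e)$. After multiplying $K$ by a phase, we have $\tilde\xi_x=\chi(x)\xi_x+O(\e)$ for all $x$.

By \eqref{bridgeJ}, $KJ(E')K^*=\chi(g)J(E)+O(\e)$. The left side is a positive multiple of $J(E)$, and $\|J(E)\|\ge c$. Hence $\chi(g)=1$. Subtracting $\sum_sp_s\tilde\xi_s=E'\tilde\xi_e$ from $\sum_sp_s\xi_s=E\xi_e$, we obtain
$$
(E'-E)\xi_e+\sum_{s\in S_0\setminus\{e\}}(1-\chi(s))\,p_s\xi_s=O(\e).
$$
By Lemma~\ref{l:out}(b), $\chi=1$ on $S_0$. This proves (H2), and Proposition~\ref{p:criterion} concludes the proof. \qed

\section{Proof of Theorems \ref{t:generic} and \ref{t:standard}}\label{s:app}

\subsection{Random generators}

Let $\Gamma$ act acylindrically and non-elementarily on a $\delta$-hyperbolic geodesic space $X$. Fix $o\in X$ and geodesics $\gamma_i=[o,g_io]$. We use the drift and matching estimates of Maher--Tiozzo and Maher--Sisto, in the form given in \cite[Theorem 2.10, Lemmas 2.13 and 2.14]{AH} for groups without non-trivial finite normal subgroups. There are $D,K_0>0$ such that, for all $\e'\in(0,1)$ and $K\ge K_0$, the following hold with probability tending to $1$:
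\begin{enumerate}[(a)]
\item each $\gamma_i$ has length at least $Dn/2$;
\item no $x\neq e$ maps a subsegment of $\gamma_i$ of length at least $\e'Dn$ into the $K$-neighbourhood of $\gamma_i$;
\item for $i\neq j$, no translate of $\gamma_i$ has a subsegment of length at least $\e'Dn$ within Hausdorff distance $K$ of such a subsegment of $\gamma_j$.
\end{enumerate}
Let $g=g_j$ be such that $\gamma_j$ has the largest length $L$, and put $d(x,y)=d_X(xo,yo)/L$. Then (B2) holds. Fix $\e>0$. Since $L\to\infty$, (B1) holds for large $n$, and so does (B3) for the edges labelled by $S'$.

Suppose that $|\beta(x)-\beta(xg_i)|>\e$. By thinness of quadrilaterals, $x\gamma_i$ and $\gamma_j$ have subsegments of length $\e L-O(\delta)$ at Hausdorff distance $O(\delta)$. By (a), (b) and (c), with $\e'=\e/4$ and $K$ large, this forces $i=j$ and $x=e$. This gives (B3). It also gives $g^2\ne e$, by taking $x=g$. So $g$ is an $\e$-bridge with probability tending to $1$, and Theorem~\ref{t:generic} follows from Theorem~\ref{t:bridge}. \qed

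\subsection{Surface groups}

Let $q=4\mathfrak g\ge8$. The group $\Gamma$ acts simply transitively on the tiles of the tiling of the hyperbolic plane by regular $q$-gons with angles $2\pi/q$. The Cayley graph is the dual graph, with vertices at the centres of the tiles. Let $\hG$ be the full symmetry group of the tiling. We construct a wall structure.

The sides of the tiles extend to complete geodesics made of sides, which we call \emph{lines}. Since $4$ divides $q$, the perpendicular to a line at a corner is again a line. An edge $a$ crosses one side $a^*$, which lies on a line $L_a$. Let $H_a$ be the set of vertices on the same side of $L_a$ as $a_+$. Then (W1) holds.

Let $L',L''$ be the lines perpendicular to $L_a$ at the endpoints of $a^*$. They bound a closed strip, and $L_a$ divides them into four rays. On each ray, take the perpendicular line at the $n$-th corner, and remove from the strip the open half-plane beyond it. The integer $n$ is fixed below. This leaves a closed convex set $Q_a=Q_{\bar a}$. Let $B_a$ be the set of vertices of $Q_a$ outside $H_a$. The strips over distinct sides of $L_a$ have disjoint interiors, so (W2) holds.

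\emph{Proof of {\rm(W3)}.} Let $b,b'$ be the two edges at $a_-$ next to $a$. Let $\Sigma_a$ be the open sector at $a_-$ between the rays through $b$ and $b'$, which has half-angle $2\pi/q$. These rays lie on the perpendicular bisectors of $b^*$ and $b'^*$.

The half-length $\ell$ of a side satisfies $\cosh\ell=\cot(\pi/q)$. A geodesic through an endpoint of $b^*$, at angle $\vartheta$ with $b^*$, is ultraparallel to the bisector of $b^*$ when $\sin\vartheta\cosh\ell>1$. This holds for $2\pi/q\le\vartheta\le\pi/2$, because $\sin(2\pi/q)\cot(\pi/q)=2\cos^2(\pi/q)>1$. Say that $L'$ passes through the common corner of $a^*$ and $b^*$. The criterion applies to $L_a$, with $\vartheta=2\pi/q$, and to $L'$, with $\vartheta=\pi/2-2\pi/q$. The line $L'$ is also ultraparallel to the bisector of $a^*$. The same holds on the side of $b'$.

So $L_a,L',L''$ lie in $\Sigma_a$ together with their ideal endpoints, and so do the half-planes beyond them. For large $n$, the four removed half-planes lie in $\Sigma_a$ as well. Thus $B_a$ contains every vertex outside $\Sigma_a$. A point lies in at most two of the $q$ sectors at $e$, and $2/q\le1/4$.

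\emph{Proof of {\rm(W4)}.} No line contained in $Q_a$ meets $a^*$. Indeed, such a line would have to be $L'$ or $L''$, and these have been cut. By compactness and local finiteness of the family of lines, there is $r$ with the following property: no geodesic segment of length $2r$ in $Q_a$, with midpoint on $a^*$, stays within distance $1$ of a line.

Let $\mathcal E=\{a:x\in B_a,\ y\in B_{\bar a}\}$. For $a\in\mathcal E$, the hyperbolic segment $[x,y]$ lies in $Q_a$ and meets $a^*$ at a point $z_a$. The nearest-point projection of any line $L$ to $[x,y]$ is an interval. Outside bounded neighbourhoods of its endpoints, this interval stays within distance $1$ of $L$. So it contains $z_a$ only near its endpoints, hence for boundedly many $a\in\mathcal E$. A carrier lies at bounded distance from its line, so the same is true of the interval spanned by its projection. A chain of $d(x,y)$ steps gives $d(x,y)$ such intervals covering $[x,y]$. Hence $|\mathcal E|\le C\,d(x,y)$.

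Theorem~\ref{t:standard}(i) now follows from Theorem~\ref{t:walls}. \qed

\subsection{Right-angled Coxeter and Artin groups}

The construction uses strongly separated hyperplanes \cite{BC}, and the metric in (W4) is a variant of the contact graph metric \cite{Ha}. The Cayley graph is the $1$-skeleton of a CAT(0) cube complex, whose half-spaces $H_a$ satisfy (W1) \cite{Sa}. Let $\hG$ be generated by $\Gamma$, the automorphisms of the defining graph and, in the Artin case, the inversions of single generators. It is transitive on directed edges.

Two walls \emph{cross} if the four intersections of their half-spaces are non-empty. Each wall is labelled by a vertex of the defining graph, and crossing walls have adjacent labels. Two vertices of a carrier can be separated only by its wall or by walls crossing it.

Let $B_a$ be the union of $\{a_-\}$ and of the sets $H_b$, where $b_-=a_-$ and the labels of $a$ and $b$ are at distance at least $3$. Every vertex other than $e$ lies in some $H_b$ with $b_-=e$. So the assumption on balls gives (W3).

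For $b$ as in the definition of $B_a$, the walls $W_a$ and $W_b$ do not cross, so $H_a\cap H_b=\emptyset$. Let $W$ be a wall crossing $W_a$, and let $H$ be its side containing $a$. Then $W$ neither equals nor crosses $W_b$. Both endpoints of $b$ lie in $H$, and $\Gamma\setminus H$ meets $H_a\subset\Gamma\setminus H_b$. Hence $H_b\subset H$. Arguing likewise with $\bar a$, we get:
\begin{equation}\label{oneside}
\text{if $W$ crosses $W_a$, then $B_a\cup B_{\bar a}$ lies on the same side of $W$ as $a$.}
\end{equation}
Distinct edges entering $H_a$ are separated by a wall crossing $W_a$, so (W2) follows.

Finally, let $\mathcal E=\{a:x\in B_a,\ y\in B_{\bar a}\}$. The walls $W_a$, $a\in\mathcal E$, are distinct and separate $x$ from $y$. By \eqref{oneside}, none of them is crossed by a wall separating $x$ from $y$. So their half-spaces are nested. Let $a,a'\in\mathcal E$ with $H_{a'}\subsetneq H_a$. Then $a_+\notin H_{a'}$, so $y\ne a_+$, and $y\in H_b\subset B_{\bar a}$ for some $b$ with $b_-=a_+$. The wall $W_b$ separates $x$ from $y$, so $H_b$ and $H_{a'}$ are nested. As $b_-\notin H_{a'}$, we must have $H_{a'}\subset H_b$. By \eqref{oneside}, no wall crosses both $W_a$ and $W_{a'}$.

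Each step inside a carrier therefore passes through at most one wall of $\mathcal E$, and $|\mathcal E|\le d(x,y)$. This is (W4), and Theorem~\ref{t:standard}(ii) follows. \qed

\section{Necessity of the assumptions}\label{s:nec}

\subsection{Asymptotic ergodicity}

We prove the remaining implication in (D2). Suppose that, along a subsequence, $|s.A_N\triangle A_N|=o(N)$ for all $s\in S$ and $|A_N|/N\to a\in(0,1)$. Let $K_N=\IND_{A_N}$, and define $\sigma_N$ as in Section~\ref{s:hopf} with $Y_N=K_N-\langle K_N\rangle$. The total mass of $\sigma_N$ tends to $a(1-a)$. Its second moment is $N^{-1}\|[P_N,K_N]\|_{\rm HS}^2$, which tends to $0$. So $\sigma_N\to a(1-a)\delta_0$, and \eqref{QM} fails at $\tau=0$.

\subsection{The choice of the generating set}

Let $\Gamma$ be an infinite finitely generated group with a subgroup $F=\{e,j\}$ of order two. An example satisfying the hypotheses of Theorem~\ref{t:generic} is $\mathrm{PSL}_2(\Z)$. If $S'$ is a finite symmetric generating set, so is $S=FS'F\setminus F$, and $Sj=S$. Hence $P_N=\rho_N(\IND_S)$ annihilates $\delta_i-\delta_{j.i}$ for every $i\in[N]$.

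If $(\rho_N)$ converges in distribution, this gives $N/2-o(N)$ orthogonal eigenvectors, each supported on a pair of points. Take the diagonal observable equal to $1$ on half of these pairs and to $-1$ on the others. Then \eqref{QE} fails for any eigenbasis containing the normalized vectors, however well the graphs expand.

\end{document}
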